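\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title{VANISHING CYCLES OF THE MIRRORS OF FANO THREEFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\res}{res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newcounter{pphcounter}[section]
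\renewcommand{\thepphcounter}{\thesection.\arabic{pphcounter}}
\newcommand{\pph}{\par\bigskip\refstepcounter{pphcounter}\noindent{\bf\thepphcounter.} }
\newcommand{\pf}{\par\medskip\noindent{\bf Proof.} }

\begin{document}
\maketitle

\begin{center}
\parbox{340pt}{\small {\bf Abstract.}
We prove a homological mirror symmetry theorem for all $59$ families of
smooth Fano threefolds that carry a full exceptional collection. For each
family we construct a Landau--Ginzburg model fibred in the
Dolgachev--Nikulin mirror K3 surfaces. For a general polarization, its
Fukaya--Seidel category is the derived category of a member of the family
over the Novikov field. For the four minimal families the models are the
modular ones, and taking Euler characteristics gives back Golyshev's theorem
on exceptional collections and vanishing cycles.}
\end{center}

\bigskip

\section{The conjecture}

\pph {\bf Exceptional collections and vanishing cycles.}
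Dubrovin's conjecture \cite{Du} compares the Euler form on an exceptional
collection with the intersection form on the vanishing cycles of a pencil.
Golyshev \cite{Go2} proved it for the minimal Fano threefolds
$\P^3,Q,V_5,V_{22}$, whose pencils are modular families of K3 surfaces.
Kontsevich's homological mirror symmetry predicts more: the vanishing cycles,
with their Floer cohomology, should generate the derived category itself.

We prove this stronger statement for every family of Fano threefolds with a
full exceptional collection. These are the $59$ families with $h^{1,2}=0$.

\pph {\bf Lattices.}
Let $F$ be a very general complex threefold in one of these families, of
Picard rank $\rho$, and put $H=-K_F$. A very general anticanonical surface
$S_F$ has Picard lattice $N=\Pic F$ \cite{Be}. The complement of $N$ in
$H^2(S_F,\Z)$ splits as $U\oplus M$, where $U$ is the hyperbolic plane. This
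follows from \cite[1.13.5]{Ni}, because the discriminant group of $N$ has at
most $\rho$ generators, and $8$ generators when $\rho=10$. Let
$\LL'\supset N\oplus M$ be the complement of this $U$ in $H^2(S_F,\Z)$.

The mirror surfaces are marked by $\LL=U\oplus\LL'$. We write its elements as
$(r,c,s)$, with square $c^2-2rs$. A \emph{root} is a vector of square $-2$.
For $z\in\LL'_\C$ put $\Omega_z=(1,z,z^2/2)$. For $D\in\LL'$ let $e^D$ be the
isometry with $e^D\Omega_z=\Omega_{z+D}$. Periods are written as $\Omega_z$
with $z=b-iy$, where $y$ lies in the positive cone containing $H$.

\pph {\bf Definition.}
Let $\omega\in M$ be primitive with $\omega^2=2n>0$. A \emph{Landau--Ginzburg
model of type $(F,\omega)$} is a projective morphism $w\colon Y\to\C$ from a
smooth threefold with trivial canonical class, such that:

i) $w$ has $2\rho+2$ critical points, all nondegenerate;

ii) the smooth fibres are K3 surfaces polarized by $\omega$, with periods
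$\Omega_z$, $z\in N_\C$;

iii) near $\lambda=\infty$ the function $z-\frac{H}{2\pi i}\log\lambda$ is
holomorphic, and the Hodge bundle, extended to $\P^1$ by the section
$\Omega_z$, has degree $1$.

Thus the fibres are Dolgachev--Nikulin mirror to $S_F$, and the monodromy at
infinity is multiplication by $K_F$. We give $Y$ a K\"ahler form whose class
on the fibres is $\omega$.

\pph \label{floer} {\bf Fukaya categories.}
Let $\Lambda$ be the Novikov field over $\C$. For a K\"ahler K3 surface
$(X,\omega)$, let $\cF(X,\omega)$ be the split-closed derived Fukaya category
over $\Lambda$ generated by graded Lagrangian spheres \cite[\S8]{Se2},
\cite{SS}. We use the following facts.

(F1) $HF^*(L,L)=H^*(S^2)$, the spaces $HF^q(L,L')$ and $HF^{2-q}(L',L)$ are
dual, and $\chi(L,L')=-[L]\cdot[L']$. A transverse point of $L\cap L'$ at
which the gradings are $\phi,\phi'$ has degree strictly between $\phi'-\phi$
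and $\phi'-\phi+2$. Graded symplectomorphisms act by autoequivalences, which
depend only on the isotopy class. The Dehn twist in $V$ takes a sphere $L$ to
$T_VL=\mathrm{Cone}(HF^*(V,L)\otimes V\to L)$ \cite{Se2,SS}.

(F2) An antisymplectic involution $\iota$ induces an anti-multiplicative
involution $\iota_*\colon HF^*(L,L')\to HF^*(\iota L',\iota L)$, by
conjugation of holomorphic polygons \cite{CMS,So}.

(F3) Let $\mathcal A$ be the directed $A_\infty$-subcategory on an ordered set
of spheres, and $\res\colon D^b\mathcal A\to\cF$ the natural functor. On the
generating exceptional collection and on all its mutations, $\res$ is
bijective on $\Hom^*$ from earlier to later objects, and it takes mutations to
twists \cite[\S5]{Se1}.

(F4) If $\omega$ is primitive and integral, then $\cF(X,\omega)$ is equivalent
to $D^b$ of a K3 surface over $\Lambda$. This surface comes from a type III
degeneration, and its Picard lattice is
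$U\oplus E_8^2\oplus\langle-\omega^2\rangle$ (Hacking--Keating \cite{HK}).

The \emph{Fukaya--Seidel category} $FS(Y,w)$ is $D^b\mathcal A$ for a
distinguished basis of vanishing cycles, ordered clockwise.

\pph \label{main} {\bf Theorem.}
{\it Fix a family of smooth Fano threefolds $F$ with $h^{1,2}=0$. There are an
integer $n_0$ and an open dense subcone of the positive cone of $M_\R$ with
the following property. For every primitive $\omega\in M$ in this subcone with
$n$ even and $n>n_0$, there exist a Landau--Ginzburg model $(Y,w)$ of type
$(F,\omega)$ and a smooth Fano threefold $F_\omega$ over $\Lambda$, in the
family of $F$, such that
$$FS(Y,w)\simeq D^b(F_\omega).$$
More precisely, there are a smooth anticanonical surface $S\subset F_\omega$
and an equivalence $\cF(X,\omega)\simeq D^b(S)$, where $X$ is a fibre of $w$.
It takes a distinguished basis of vanishing cycles to the restriction of a
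full exceptional collection on $F_\omega$, up to shifts. The period map of $w$
does not depend on $\omega$, and for minimal $F$ it is the modular one of
\cite{Go1,Go2}.}

\medskip
The second statement implies the first. Indeed, by Serre duality, restriction
to an anticanonical divisor is a quasi-isomorphism on $R\Hom(E,E')$ for every
exceptional pair $(E,E')$. It also gives $\chi(E_i,E_j)=-[V_i]\cdot[V_j]$ for
$i<j$, which for minimal $F$ is the theorem of \cite{Go2}.

\pph \label{MM} {\bf Three kinds of threefolds.}
By the Mori--Mukai list \cite{MM}, $F$ is the blowup along $m\ge0$ disjoint
smooth rational curves $C_1,\dots,C_m$ of one of the following threefolds
$F_0$:

(I) $\P^3$, $Q$, $V_5$ or $V_{22}$ (with $m=0$ for $V_{22}$);

(II) a Fano $\P^1$-bundle over $B=\P^2$, or one of the bundles $\P(\OO^2)$ and
$\P(\OO\oplus\OO(1,1))$ over $B=\P^1\times\P^1$;

(III) the blowup of $\P^3$ along a line.

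Case (I) covers the minimal families, 2-20, 2-21, 2-22, 2-26, 2-27, 2-29,
2-30, 2-31, 2-33, 3-10, 3-12, 3-15, 3-18, 3-20, 3-25 and 4-6. Case (III) is
used for five families. For 4-4 and 4-9 the centres are an exceptional fibre
together with a conic or a line. For 5-1 and 5-2 they are two exceptional
fibres together with a conic or a line. For 4-12 they are two exceptional
fibres. The other $34$ families fall under (II).

The system $|H|$ is free along the exceptional divisors of $F\to F_0$.
Containing one of their fibres imposes two conditions, so $S_F$ contains none.
Hence $S_F$ embeds in $F_0$, and the $C_j$ are disjoint $(-2)$-curves on it.
Let $F_i$ be the blowup along $C_1,\dots,C_i$, and put
$H_i=-K_{F_0}-C_1-\dots-C_i\in N$. The class $H_i=H+\sum_{j>i}C_j$ is ample on
$S_F$, since $H_i\cdot C_j=-K_{F_0}\cdot C_j>0$ for $j>i$.

Let $h\in N$ come from the ample generator of $\Pic F_0$ in case (I), of
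$\Pic\P^2$ in case (II), and of $\Pic\P^3$ in case (III). For
$B=\P^1\times\P^1$ let $h=h_1+h_2$ be the sum of the rulings. In cases (II)
and (III), the curves on $S_F$ orthogonal to $h$ are finitely many disjoint
$(-2)$-curves $\delta$, namely fibres of $F_0\to B$ or $F_0\to\P^3$. We call
them \emph{vertical}.

\section{Periods and special Lagrangian spheres}

\pph \label{gen} {\bf Moduli.}
Let $P=\omega^\perp\subset\LL'$, so that
$P\simeq U\oplus E_8^2\oplus\langle-2n\rangle$. We require that $\omega$ be
orthogonal to no $\delta\in M^*$ with $-10\le\delta^2<0$. This removes a
locally finite set of hyperplanes from the positive cone.

A root of $U\oplus P$ outside $U\oplus N$ then projects to a vector of
positive square in $(U\oplus N)_\Q$. So it is orthogonal to no $\Omega_z$ with
$z\in N_\C$. Likewise, the ample cone of $S_F$ lies in one Weyl chamber
$\Amp\subset P_\R$, and the $(-2)$-curves of $S_F$ are simple roots of $P$.
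Every root $C\in P$ has $C\cdot P=\Z$, for otherwise $C\equiv\omega$ modulo
$2$ and $n$ would be odd.

Let $N'\subset P$ be a primitive hyperbolic sublattice. Let $\Gamma(N')$ be
the group of isometries of $U\oplus N'$ that preserve the period domain and
act trivially on the discriminant group. Let $\fM(N')$ be the following smooth
orbifold. Its charts are the quotients of neighbourhoods of periods $\Omega_z$
by the Weyl group of the roots orthogonal to $\Omega_z$, and they are glued by
$\Gamma(N')$. By the Torelli theorem, $\fM(P)$ is the moduli stack of
polarized K3 surfaces with du Val singularities \cite{Hu2}. A smoothing
parameter for the node of a root $v$ is $(\Omega\cdot v)^2$. Let $\cL$ be the
Hodge bundle.

\pph \label{adm} {\bf Definition.}
A holomorphic map $f\colon\C\to\fM(N')$ is \emph{admissible of degree $H'$}
if:

a) at each point, the roots of $U\oplus N'$ orthogonal to the period are, up
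to sign, pairwise orthogonal, and each $(\Omega\cdot v)^2$ has a simple zero
there;

b) $z-\frac{H'}{2\pi i}\log\lambda$ is holomorphic at infinity, and
$\deg f^*\cL=1$;

c) $H^1(\P^1,f^*T)=0$, where the tangent bundle is extended over infinity by
the constant vector fields on $N'_\C$.

If the curve meets no new root hyperplane in a larger lattice, it stays
admissible there, because the new normal directions form copies of
$\cL^{-1}=\OO(-1)$. By \ref{gen}, an admissible curve for $N$ of degree $H$
with $2\rho+2$ nodes defines a model of type $(F,\omega)$. It is algebraic,
since by b) it extends to the Baily--Borel compactification.

\pph {\bf Visible roots.}
Let $z\in P_\C$ lie on no root hyperplane, and let $v\in U\oplus P$ be a root.
Rescale $\Omega_z$ to $\kappa+i\beta$ with $\kappa^2=\omega^2$,
$\beta\cdot v=0$ and $\kappa\cdot v>0$. Put
$\kappa_t=\kappa+\frac t2(\kappa\cdot v)v$. The planes
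$\langle\kappa_t,\beta\rangle$, $0\le t\le1$, form a path in the period domain
from $z$ to $v^\perp$. We say that $v$ is \emph{visible} from $z$ if this path
meets no root hyperplane except $v^\perp$ at its end. The \emph{phase} of $v$
is a branch of $\frac1\pi\arg(\Omega_z\cdot v)$.

\pph \label{slag} {\bf Lemma.}
{\it A visible root is the class of a unique special Lagrangian sphere for the
Ricci-flat metric. Up to shift, this sphere is isomorphic in $\cF$ to the
vanishing cycle along the above path. For visible roots $v\ne\pm v'$ with
phases $\phi,\phi'$, the Floer cohomology of the two spheres lies in degrees
$[\phi'-\phi,\phi'-\phi+2]$. If $\phi'-\phi=-1$, it lies in degree $0$.}

\pf Rotate to the complex structure with K\"ahler form $\kappa$. Its Picard
lattice is $\{\omega,\beta\}^\perp$, its curves are special Lagrangian, and
$v$ is effective. By visibility, $\kappa_t$ is K\"ahler for $t<1$, so
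$\kappa_1$ is nef and big. The components of a divisor in the class $v$ are
orthogonal to $\kappa_1$. Hence they are roots, and by visibility they equal
$v$. So $v$ is the class of a smooth rational curve $L$.

These spheres vary smoothly along the path. They also exist in all smooth
fibres near its end. Therefore the local monodromy, which is the Dehn twist in
the vanishing cycle $V$, preserves $L$ up to Hamiltonian isotopy. It reverses
the class of $L$, so $T_VL\simeq L[k]$ with $k$ odd. The map $L\to T_VL$ is
then zero, and $L$ is a summand of $HF^*(V,L)\otimes V$. Both objects have
$\mathrm{End}^0=\Lambda$, so $L$ is a shift of $V$.

The bound on degrees follows from (F1) after a small perturbation. If
$\phi'-\phi=-1$, both spheres are holomorphic for the same complex structure.
Make them transverse by a small Hamiltonian perturbation that is holomorphic
near their intersection points. All generators then have degree in $(-1,1)$.
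\qed

\pph \label{G} {\bf The large volume region.}
A root $(r,c,s)$ with $r\neq0$ is orthogonal to $\Omega_{b-iy}$ if and only if
\begin{equation}\label{hole}
y\cdot(b-c/r)=0,\qquad y^2=2/r^2+(b-c/r)^2 .
\end{equation}
A root $(0,C,k)$ is orthogonal to $\Omega_z$ if and only if $z\cdot C=k$. So
the convex set
$$\cG=\{b-iy:\ y\in\Amp,\ y^2>2\}$$
meets no root hyperplane. We identify all fibres over $\cG$ with one
symplectic manifold $(X,\omega)$, graded by $\Omega_z$. The isometries $e^D$,
$D\in P$, give graded symplectomorphisms $\mu_D$, with
$\mu_{D+D'}\simeq\mu_D\mu_{D'}$.

Let $L_D=\mu_DL_0$ be the vanishing cycle along $z=D-iy$, $y^2\searrow2$, of
phase $0$. For a simple root $C$, let $V_{C,k}$ be the vanishing cycle along a
path in $\cG$ to a general boundary point with $z\cdot C=k$. We need three
properties.

(V1) \emph{If $D\cdot C=k$, then $L_D$ and $V_{C,k}$ can be made disjoint.}
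Take $y$ general on the wall $C^\perp$ with $y^2=2$. By \eqref{hole}, the
fibre over $D-iy$ has exactly two nodes, and these are their vanishing cycles.

(V2) \emph{The root $(0,C,k)$ is visible from all of $\cG$.} Along its path
the direction of $y$ is $y+\frac t2(y\cdot C)C$. The number $1/y^2$ is the
square of the projection of $(0,0,1)$ to $\langle\kappa_t,\beta\rangle$. It
decreases, because $\kappa_t^2$ increases while $\kappa_t\cdot(0,0,1)$ is
constant. So the path stays in $\cG$ until its end. We grade all $V_{C,k}$ by
phases in one open interval of length $1$. Then
$\mu_DV_{C,k}=V_{C,k+D\cdot C}$, and $HF^q(V_{C,k},V_{C,l})=0$ for $q\ge3$.

(V3) \emph{The product of the Dehn twists in $V_{C,k}$ and $V_{C,k+1}$ is
$\mu_C$.} Take a line $z_0+\C C$ through a general point of the wall with
$y^2$ large. Its quotient by the reflections in the roots $(0,C,l)$ has
coordinate $2\cos(\pi z\cdot C)$ and two nodal fibres, at $\pm2$. A loop around
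both lifts to the translation by $-C$. No shift occurs, since $\Omega_z$
descends to a nowhere vanishing relative form.

\section{Modular curves}

\pph \label{table}
Let $h^2=2\nu$. The periods $z=(x-iy)h$ form a hyperbolic plane. A root
$(r,ch,s)$ with $r>0$ is orthogonal to one point of it, its \emph{hole}
$x=c/r$, $y=1/(r\sqrt\nu)$. Consider the following roots $v_k=(r,c,s)$,
continued periodically by $e^{dh}$.
$$
\begin{array}{c|c|c|l|l}
 &\nu&d&\text{roots}&\text{slopes}\\ \hline
\P^3&2&4&(1,0,1),(1,1,3),(1,2,9),(1,3,19)&2,6,10,14\\
Q&3&3&(1,0,1),(1,1,4),(2,3,14),(1,2,13)&3,6,12,15\\
V_5&5&2&(1,0,1),(2,1,3),(1,1,6),(2,3,23)&1,9,11,19\\
V_{22}&11&1&(1,0,1),(3,1,4),(2,1,6),(3,2,15)&1,10,12,21\\
\P^2&1&3&(1,0,1),(1,1,2),(1,2,5)&\\
\P^1\times\P^1&2&2&(1,0,1),\ (1,h_1,1)\text{ and }(1,h_2,1),\ (1,1,3)&
\end{array}
$$
In the last row, the two middle roots share the hole $x=y=\frac12$.

The half-turns about the holes generate a subgroup $G$ of index $d$ in the
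Fricke group of level $\nu$. The quotient by $G$ is $\C$, with one cusp of
width $d$, and the listed holes represent its elliptic points, all of order
$2$. For the first four rows see \cite{Go1,Go2} and \cite[\S5]{NV}. In the
last two rows, $G$ lies in the triangle groups $(2,3,\infty)$ and
$(2,4,\infty)$. The open vertical rays from the listed holes to the cusp lie
outside all isometric circles of the Fricke group. Hence the rays over any one
period form a distinguished system of vanishing paths.

We obtain curves $f\colon\C\to\fM(\Z h)$, or $\fM(\Pic B)$ in the last row.
The Kodaira--Spencer map gives $\deg f^*\cL=e/2-1$, where $e$ is the number of
elliptic points. This is $1$ in the first four rows and $\frac12$ in the last
two.

In the first five rows $f^*T=\OO(1)$. In the last row $f^*T=\OO(1)\oplus\OO$.
The second summand consists of the deformations
$\Omega+\psi(\lambda)(\lambda-\lambda_1)^{-1/2}(h_1-h_2)$. Here $\Omega$ is a
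generator of $f^*\cL$ over $\C$, the fibre over $\lambda_1$ has two nodes, and
$\psi$ is bounded at infinity. In particular, the first four curves are
admissible of degree $dh$.

\pph \label{noholes} {\bf Other roots.}
Let $D_\perp$ be the projection of $D\in P$ to $h^\perp$. A root $(r,D,s)$
orthogonal to a point of our hyperbolic plane either is $(0,D,0)$ with
$D\cdot h=0$, or has $D_\perp^2>-2$. We claim that, for the class $h$ of
\ref{MM}, the inequality $D_\perp^2>-2$ forces $D\in\Z h$, or $D\in h_i+\Z h$
in the last row.

By \ref{gen} we may assume $D\in N$. In case (I), $D=bh+\sum a_jC_j$ and
$D_\perp^2\le-2\sum a_j^2$. In cases (II) and (III), change $D$ by a sign and
a multiple of $h$ so that $0\le D\cdot h\le\nu\le2$. If $D\neq0$, the Hodge
index theorem gives $D^2=0$. So $S_F$ carries an elliptic pencil of degree at
most $\nu$. This is impossible if $|h|$ is free and $\nu=1$, or if $|h|$ is
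free and birational and $\nu=2$. For $\P^1\times\P^1$, the pencil cannot have
degree $1$ on $h_1$ or $h_2$. So it is $h_1$ or $h_2$, and then so is $D$.
This proves the claim.

Thus the only other roots that the modular curve meets are $\pm(0,\delta,0)$
for vertical curves $\delta$, and their hyperplanes contain it.

\pph \label{helix} {\bf Proposition.}
{\it Take one of the first four rows, with $h\in\Amp$, and assume that
$D_\perp^2>-2$ only for $D\in\Z h$. Let $K_k$ be the vanishing cycle over the
hole of $v_k$, of phase $0$ on its vertical ray. Then $HF^*(K_i,K_j)$ lies in
degree $0$ for $i<j$, and is spanned by products of morphisms
$K_l\to K_{l+1}$. Moreover $K_{k-4}[3]$ is isomorphic to a complex
$$Q_3\to Q_2\to Q_1\to K_k,$$
with $Q_p$ a sum of copies of $K_{k-p}$. The product of the Dehn twists in
$K_1,\dots,K_4$ is $\mu_{-dh}[2]$.}

\pf In the coordinates $(x,\xi)$, $\xi=\nu(x^2+y^2)$, geodesics are straight
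lines and the hole of $(r,c,s)$ is $(c/r,s/r)$. Join consecutive holes by
segments. Their slopes are listed in the table and increase by $2\nu d$ with
each period. So the region $\Pi$ above this broken line is convex, and the
holes of the $v_k$ are its vertices.

The concave function $\xi-\nu x^2$ equals $1/r^2$ at a hole of rank $r$. Any
further hole in $\Pi$ would therefore have smaller rank than the largest rank
in the row. But all holes of such ranks are vertices. Hence each $v_k$ is
visible, along a segment, from every point of $\Pi$ other than a vertex.

The phase of $v_k$ lies in $(0,1)$ to the right of its hole and in $(-1,0)$ to
the left. On the segment between the holes of $v_i$ and $v_j$, the two periods
are proportional over $\R$. So $\phi_j-\phi_i=-1$ there, and \ref{slag} gives
the first claim.

The directed category on $K_{k-3},\dots,K_k$ is thus an ordinary algebra. Let
$Q_\bullet$ be the minimal projective resolution of the simple module $\Sigma$
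at the last vertex. This module is the left mutation of the last projective
through the other three. By (F3) and Picard--Lefschetz theory,
$$\res\Sigma\simeq T_{K_{k-3}}T_{K_{k-2}}T_{K_{k-1}}K_k\simeq K_{k-4}[l]$$
for some $l$. On $U\oplus\Z h$, the product of the four reflections is
$\pm e^{-dh}$ and has determinant $1$. So it is $e^{-dh}$, and $l$ is odd. The
complex $Q_\bullet$ shows that $HF^*(K_{k-4},\res\Sigma)=H^*(S^2)[l]$ lies in
degrees $[-3,0]$. Hence $l=3$. Applied to $K_4$, this also fixes the shift in
the last claim.

By (F3), $\Ext^p(\Sigma,K_j)=0$ for $p\ne3$ and $k-3\le j<k$, where $K_j$ now
denotes the projective module. So for $p=1,2$, each indecomposable summand of
$Q_p$ receives a nonzero map from $Q_{p+1}$. Otherwise the projection to that
summand would be a nonzero class in $\Ext^p$. Maps in a minimal resolution
raise the index strictly. Hence the summands of $Q_p$ have index at least
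$k-p$, and also at most $k-p$.

Finally, for every $i<k$ the complex $HF^0(K_i,Q_\bullet)$ is exact in degree
$0$. For $i\le k-4$ this holds because it computes $HF^*(K_i,K_{k-4})[3]$, and
for the other $i$ by the choice of $Q_\bullet$. So $HF^0(K_i,K_k)$ is spanned
by morphisms that factor through $K_{k-1}$. \qed

\section{The mirror K3 surface}

\pph \label{quartic} {\bf A quartic class.}
For large $n$ there is $h_0\in\Amp\cap P$ with $h_0^2=4$ that satisfies the
hypothesis of \ref{helix}. The complement of a class of square $4$ in $\LL'$
is $U\oplus M_0$, with $M_0=E_8^2\oplus\langle-4\rangle$. Primitive vectors of
$\LL'$ of a given square form one orbit. So it suffices to find a primitive
$\omega'=(a,b,x)\in U\oplus M_0$ with $2ab+x^2=2n$ that is orthogonal to no
$\delta=(\alpha,\beta,u)\in U\oplus M_0^*$ with $-2\le\delta^2<0$.

Fix a large prime $a$, and let $n>a^2$. If $\delta\perp\omega'$, then
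$\delta-\frac\alpha a\omega'$ has square $\delta^2+2n\alpha^2/a^2\le0$. So
$\alpha=0$, the vector $u$ lies in a fixed finite set, and
$u\cdot x\equiv0\bmod a$. The quadric $x^2\equiv2n\bmod a$ in $17$ variables
is not covered by boundedly many hyperplanes. This gives $x$, and then $b$.

In \ref{comm}--\ref{equiv}, $K_k=L_{kh_0}$.

\pph \label{lef} {\bf Lemma.}
{\it Let $\iota$ be an antiholomorphic involution of $X$ with
$\iota^*\omega=-\omega$ and $\iota^*\Omega=\bar\Omega$. Orient its fixed
surface $\Sigma$ by $\Re\Omega$. For a graded sphere $L$, the supertrace of
$\iota_*$ on $HF^*(\iota L,L)$ is $\pm[\Sigma]\cdot[L]$.}

\pf Make $L$ transverse to $\iota L$. On the Floer complex, $\iota_*$ is a
signed permutation of the generators followed by a continuation map. The
latter is the identity modulo positive powers of the Novikov variable. The
supertrace is an integer, so it is the sum of the local contributions of the
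points of $L\cap\Sigma$.

At such a point, choose unitary coordinates in which $\iota$ is conjugation
and $TL=e^{i\theta_1}\R\oplus e^{i\theta_2}\R$, with grading
$(\theta_1+\theta_2)/\pi$. The orientation line is the determinant of the sum
of two rank one Cauchy--Riemann operators. They have boundary paths
$e^{it\theta_j}\R$, $|t|\le1$, and indices
$i_j=\lfloor2\theta_j/\pi\rfloor+1$. We use the Pin structure pulled back from
$t=0$, which is invariant.

The kernel of the $j$-th operator is a space of jets at the boundary point
$t=0$, and its cokernel is a space of polar parts there. The involution acts
on terms of order $l$ by $(-1)^l$. So it acts on the determinant by
$(-1)^{i_j(i_j-1)/2}$. The contribution to the supertrace is
$$\prod_j(-1)^{i_j(i_j+1)/2}=\operatorname{sign}(\sin\theta_1\sin\theta_2).$$
Up to a universal sign, this is the local intersection number. \qed

\pph \label{comm} {\bf Commutativity.}
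Take $z=-iyh_0$ with $y$ large. The isometry that is $1$ on $U$ and $-1$ on
$\LL'$ sends $\Omega_z$ to $\bar\Omega_z$ and $\omega$ to $-\omega$. By the
Torelli theorem it comes from an involution $\iota$ as in \ref{lef}, and
$\iota K_j=K_{-j}$.

For the complex structure with K\"ahler form $\Re\Omega_z$, the map $\iota$ is
a holomorphic involution with invariant lattice $U$. So it is the fibrewise
inversion of a Weierstrass fibration, with section $\sigma=(1,0,1)$ and fibre
$\varphi=(0,0,-1)$. It fixes the section and a trisection, and
$[\Sigma]=4\sigma+6\varphi=(4,0,-2)$. Hence $\iota_*$ has trace $\pm10$ on the
$10$-dimensional space $HF^0(K_{-1},K_1)$, and is a scalar there.

Choose an isomorphism $\alpha\colon\iota K_0\to K_0$. Then
$\iota_*\alpha=\pm\alpha$. So the pairing
$(x,x')\mapsto x\circ\alpha\circ\iota_*x'$ on the $4$-dimensional space
$HF^0(K_0,K_1)$ is symmetric or alternating. By \ref{helix} its values span
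$HF^0(K_{-1},K_1)$, so it is symmetric.

The same holds at every $K_k$. We can therefore identify all the spaces
$HF^0(K_k,K_{k+1})$ with one space $W$ so that composition gives surjections
$$\Sym^{j-i}W\to HF^0(K_i,K_j).$$
For $j>i$ the target has dimension $2(j-i)^2+2$. The kernel for $j-i=4$ is
thus spanned by a quartic $s_i$. The kernel for $j-i=5$ has dimension $4$ and
contains $Ws_i$ and $Ws_{i+1}$, so the $s_i$ are proportional. Comparing
dimensions gives $HF^0(K_i,K_j)=R_{j-i}$, where $R=\Sym W/(s_0)$. Let
$S=\operatorname{Proj}R$.

\pph \label{equiv} {\bf Proposition.}
{\it There is an equivalence $\Perf S\simeq\cF(X,\omega)$ with
$\OO(k)\mapsto K_k$. The quartic $S$ is smooth, it is not defined over
$\bar\Q$, and $\Pic S$ has rank $19$ and discriminant $2n$.}

\pf The directed category on all the $K_k$ lies in degree $0$. So it gives a
functor from perfect graded $R$-modules to $\cF$.

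The complex in \ref{helix} is the truncated Koszul complex of $W$. The missing
Koszul differential is a nonzero class in
$HF^0(K_{k-4}[3],Q_\bullet)=\Lambda$, hence an isomorphism. So the functor
kills the Koszul complexes. These generate the torsion modules, and the
functor descends to $\Perf S$. It is bijective on $\Hom^*(\OO(i),\OO(j))$ for
$i<j$. Any four consecutive $\OO(k)$ split-generate, so it is fully faithful.
Let $\cC$ be its image.

For a simple root $C$ and $l\ge2$, the natural map
$$V_{C,k}\to(T_{K_1}\cdots T_{K_4})^lV_{C,k}\simeq\mu_{-4lh_0}V_{C,k}[2l]$$
has its cone in $\cC$, and it is zero by (V2). So $V_{C,k}\in\cC$.

By Kov\'acs's theorem \cite{Kov}, for some $l\ge2$ the class $4lh_0$ is a sum
of simple roots. By \ref{helix} and (V3), a product of Dehn twists in spheres
of $\cC$ is then isotopic to the shift $[2l]$. For any sphere $L$, the
resulting map $L\to L[2l]$ is zero and has its cone in $\cC$. Hence $\cC=\cF$.

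By (F4), $\Perf S$ is the derived category of a K3 surface that is not defined
over $\bar\Q$. So $S$ is smooth and is a Fourier--Mukai partner of that
surface. The remaining claims follow. \qed

\pph \label{dict} {\bf Proposition.}
{\it There is an isometry $P\simeq\Pic S$, taking $\Amp$ to the ample cone,
under which $L_D\simeq\OO(D)$ up to an even shift and
$V_{C,k}\simeq\OO_C(k-1)$ up to a shift.}

\pf The functor $\mu_{h_0}$ takes each $\OO(k)$ to $\OO(k+1)$, and hence takes
skyscraper sheaves to skyscraper sheaves. By \cite[5.23]{Hu1} it is
$\otimes\OO(1)$ composed with an automorphism that preserves $\OO(1)$. So a
power of it is $\otimes\OO(l)$ with $l>0$.

Each $\mu_D$ commutes with this power. Thus $\mu_D\OO_x$ has finite support,
and it is a shifted skyscraper sheaf by \cite[4.5]{Hu1}. Therefore $\mu_D$ is
a composition of an automorphism, a line bundle twist and a shift. The shift
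is even, because $\mu_D$ is unipotent on the numerical Grothendieck group,
which is spanned over $\Q$ by the $L_D$.

So $L_D$ is an even shift of a line bundle. Since
$\chi(L_D,L_{D'})=2+(D-D')^2/2$, we get an isometric embedding $P\to\Pic S$.
It is onto, as the discriminants agree, and it sends $h_0$ to $\OO(1)$.

Let $\pi$ be the contraction of the curve $C$. By (V1), $V_{C,0}$ is
orthogonal to all line bundles pulled back by $\pi$, so $R\pi_*V_{C,0}=0$. Its
cohomology sheaves are then sums of copies of $\OO_C(-1)$. Having no negative
self-extensions and only scalar endomorphisms, it is a shift of $\OO_C(-1)$.
For general $k$, argue in the same way after twisting by $D$ with
$D\cdot C=k$. \qed

\pph \label{real} {\bf The threefold $F_\omega$.}
By \cite{Be}, the pairs (threefold in the family of $F$, anticanonical
surface) dominate the moduli space of $N$-polarized K3 surfaces. The structure
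described in \ref{MM} deforms with the pair. So it is present for all periods
outside a proper Zariski closed set $Z$.

The period domain is a tube domain over the positive cone of $M$. The
$P$-polarized surfaces correspond to the line $\C\omega$ in it, which covers a
modular curve. A nonzero holomorphic function cannot vanish on an open subset
of $iM_\R$. So for $\omega$ in an open dense cone, this curve is not contained
in $Z$, and meets it in finitely many points. This is our last condition on
$\omega$.

The field isomorphisms $\Lambda\simeq\C$ turn $S$ into infinitely many
non-isomorphic complex K3 surfaces with Picard lattice $P$. They all lie on
this modular curve, since $P$ has only one primitive embedding in the K3
lattice \cite[1.14.2, 1.6.1]{Ni}. One of them lies outside $Z$. Transporting
back to $\Lambda$, we obtain a Fano threefold $F_\omega\supset S$ with the
structure of \ref{MM}, compatibly with $N\subset\Pic S$.

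From now on the $F_i$ are the corresponding threefolds over $\Lambda$. Call a
curve \emph{good for $F_i$} if it has the following two properties. It is
admissible for $N$ of degree $H_i$. Some distinguished basis, based at a point
near infinity with period in $\cG$, consists of shifts of the restrictions to
$S$ of a full exceptional collection on $F_i$. We have to find a good curve for
$F_m=F_\omega$.

\section{$\P^3$, $Q$, $V_5$ and $V_{22}$}

\pph \label{caseI} {\bf Proposition.}
{\it In case {\rm(I)} the modular curve is good for $F_0$.}

\pf It is admissible for $N$ by \ref{table} and \ref{noholes}. The roots
$v_0,\dots,v_3$ are the Mukai vectors of the restrictions of the full
exceptional collections of Beilinson, Kapranov, Orlov and Kuznetsov; see
\cite[\S5]{NV}. The $K_k$ of rank one are the sheaves $\OO(jh)$ by \ref{dict}.
There is no shift, because of the first claim of \ref{helix}.

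Let $K=K_k$ have rank $2$ or $3$, and twist it so that $0<c/r<1$. By
\ref{helix}, $\Hom^*(\OO(-jh),K)$ and $\Hom^*(K,\OO(jh))$ lie in degree $0$
for large $j$. So $K$ is a vector bundle. By the same proposition, $K$ and
$K^\vee(h)$ are globally generated and have no nonzero maps to $\OO$. The
restricted exceptional bundle has these properties too. Two slope stable
bundles with the same root as Mukai vector are isomorphic. So it suffices to
show that these properties imply stability.

If they do not, then $K$ or $K^\vee(h)$ has a destabilizing torsion free
quotient of rank one. Its determinant $D$ is nef and nonzero. It satisfies
$D\cdot h\le\nu$ in rank $2$, and $D\cdot h\le44/3$ in rank $3$. Hence
$D_\perp^2\ge-(D\cdot h)^2/2\nu>-10$, and $D\in N$ by \ref{gen}.

For $V_{22}$ this is impossible, since $N=\Z h$. Otherwise write
$D=bh+\sum a_jC_j$. The degree of $\sum a_jC_j$ is congruent to $D\cdot h$
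modulo $2\nu$, so it is at least $D\cdot h$ in absolute value. It follows that
$D^2\le-2\sum a_j^2<0$, a contradiction. \qed

\section{$\P^1$-bundles}

\pph \label{def}
We shall glue curves by means of the usual deformation theory of sections
\cite[II.1]{Kol}. Let $\cC$ be a flat family of compact nodal curves over a
disc, and $\fX\to\cC$ a holomorphic submersion. Then a section $s$ over the
central fibre with $H^1(s^*T_{\fX/\cC})=0$ extends to the nearby fibres.

Only the germ of $\fX$ along $s$ matters. For a map from a disc $\Delta$ to an
orbifold $\fM$, the charts of $\fM$ glue to a germ of a manifold along the
graph. We denote this germ by $\Delta\times\fM$.

\pph \label{caseII} {\bf Proposition.}
{\it In case {\rm(II)} there is a good curve for $F_0$.}

\pf Write $F_0=\P(E)$, with tautological class $\xi$. Put $N_B=\Pic B$,
$N'=N_B\oplus\Z\xi$ and $A=-K_B=dh$. Then
$$H_0=2A+\eta,\qquad\eta=2\xi-c,\qquad c=c_1(E)+A\in\Z h,\qquad
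\eta\perp N_B.$$
We have $\eta^2=(-K_{F_0})^3-8K_B^2\le-10$, so $N'$ contains no vertical
curve.

Let $f_B$ be the modular curve of $B$, with its coordinate $\zeta$ scaled so
that $z=\frac A{2\pi i}\log\zeta+O(1/\zeta)$. Its monodromy at infinity is
$-e^{-A}$ on $U\oplus N_B$ and is trivial on $\eta$. So the map
$\eta\mapsto-\eta$, fixing $U\oplus N_B$, lies in $\Gamma(N')$ up to sign.

\smallskip
\emph{The curve.} For $g\in N_{B,\C}$ and $\psi\in\C\eta$ put
\begin{equation}\label{bundle}
z=\frac1{2\pi i}\Bigl(A\log\frac{\lambda^2-4}{\eps^2}+\eta\log u\Bigr)
+g+(u-u^{-1})\psi,\qquad u+u^{-1}=\lambda .
\end{equation}
The choices of $u$ and of the logarithms do not affect the point of
$\fM(N')$.

Let $\cC$ be the family of curves over the $\eps$-disc whose central fibre is
the $\lambda$-line with two more lines attached at $\lambda=\pm2$. These two
\emph{leaves} have coordinates $\zeta$ given by
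$\lambda=\pm(2+\eps^2\zeta/4)$. Fix a large $R$. Over the part of $\cC$ where
both $|\zeta|>R$, let $\fX$ have fibre coordinates $(g,\psi)$, with
$\lambda\psi$ in place of $\psi$ at infinity. Over the two discs $|\zeta|<2R$,
let $\fX$ be the product of the disc with the deformation to the normal cone
of $\fM(N_B)\to\fM(N')$, with parameter $\eps$.

On the overlap near $\lambda=2$, the component of \eqref{bundle} in $N_{B,\C}$
is $\frac A{2\pi i}\log\zeta+g+O(\eps^2)$. The component along $\eta$, divided
by $\eps$, is $\sqrt\zeta\,(\psi+\eta/4\pi i)+O(\eps^2)$. So \eqref{bundle}
glues the two pieces, also for $\eps=0$. Near $\lambda=-2$ there is an extra
term $\eta/2=\xi-c/2$. It is absorbed by applying $e^{-\xi}$ and multiplying
$\zeta$ by a root of unity.

Define $s$ on the central fibre as follows. On the $\lambda$-line take
$g=\psi=0$. On each leaf take $f_B$ together with a section of the normal
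bundle $\cL^{-1}\otimes\eta$. Since $\deg f_B^*\cL=\frac12$, the sections with
bounded $\psi$ form a line, and we take the one with $\psi(\infty)=0$.

On the $\lambda$-line, $s^*T$ is a sum of copies of $\OO$ and $\OO(-1)$. On a
leaf it is an extension of $f_B^*T$ by $\OO$, so it is globally generated.
Hence $H^1(s^*T)=0$, and $s$ extends to small $\eps\neq0$. Off the two discs,
taking $|u|\ge1$, we have
\begin{equation}\label{ample}
-2\pi\Im z=A\log\frac{|1-u^{-2}|^2}{|\eps|^2}+H_0\log|u|+O(1),
\end{equation}
and the coefficient of $A$ is at least $\log R-O(1)$. So we get a curve $f$ in
$\fM(N')$ whose nodes are exactly those of the two leaves. It has degree
$2A+\eta=H_0$, Hodge degree $\frac12+\frac12$, and $f^*T=s^*T$. Thus it is
admissible for $N'$.

\smallskip
\emph{No new nodes in $\fM(N)$.} By \ref{noholes} and \eqref{ample}, only the
roots $(0,\delta,k)$ with $\delta$ vertical could be met. Here
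$\delta\perp N_B$ and $\delta\cdot\eta=2$. Off the two discs, these roots are
met at the zeros of
$$\Theta=2-\exp(2\pi i\,z\cdot\delta)-\exp(-2\pi i\,z\cdot\delta).$$
This function is single valued and holomorphic, with a double pole at
infinity.

On the two discs, the relevant root is $(0,\delta,0)$ or $(0,\delta,1)$, and it
is invariant under monodromy. Its pairing with a generator of $f^*\cL$ is a
holomorphic function. Let $l_\pm\ge0$ be its numbers of zeros. Since the
leaves have Hodge degree $\frac12$, the winding numbers of $\Theta$ on the
boundaries of the discs are $2l_\pm+1$. So $\Theta$ has
$$2-(2l_++1)-(2l_-+1)=-2(l_++l_-)$$
zeros off the discs. All these counts must therefore vanish, and $f$ is
admissible for $N$.

\smallskip
\emph{Vanishing cycles.} The vanishing cycles of $f_B$ along the vertical rays
are the $L_D$, where $\OO(D)$ runs through a standard full exceptional
collection of line bundles on $B$. For the two roots over $x=\frac12$, slide
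$b$ from $h/2$ to $h_i$. By \eqref{hole}, another root with $r\ne0$ could be
met only if $r=1$ and $c\cdot h=2$, $c_\perp^2>-1$. This is excluded by
\ref{noholes}.

Place the base point far up in the half-plane $\Im\lambda>0$, and join it to
the two leaves within that half-plane. Along the two paths $\arg u$ tends to
$0$ and to $\pi$. So the second leaf contributes a similar collection twisted
by $\xi$.

By \eqref{ample} the paths lift to $\cG$, except that near a leaf they may
wind around the hyperplanes of $(0,\delta,0)$ or $(0,\delta,1)$. By (V1) this
does not change the cycles of that leaf. By \ref{dict}, we have obtained the
restriction of the collection in Orlov's decomposition
$D^b(F_0)=\langle D^b(B),D^b(B)\otimes\OO(\xi)\rangle$ \cite{Or}. \qed

\section{Blowups}

\pph \label{glue} {\bf Lemma.}
{\it Let $f$ be admissible for $N'$ of degree $H'$, and let $C\in N'$ be a root
with $H'\cdot C>0$. Assume that the segment from $H'-C$ to
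$H'+\frac12(H'\cdot C)C$ lies in the positive cone. Assume also that it is
orthogonal to no root of $N'$, except to $\pm C$ at its second end. Then there
is an admissible curve $f_\eps$ of degree $H'-C$, close to $f$ on a large disc,
with exactly two more nodes.}

\pf Fix a large $R$. For $|\lambda|>R$ and bounded $g\in N'_\C$ put
\begin{equation}\label{blow}
\begin{gathered}
\sigma=\frac{H'}{2\pi i}\log\lambda+g,\qquad a=\exp(-2\pi i\,\sigma\cdot C),\\
z=\sigma-\frac C{2\pi i}\log u,\qquad u+\frac au=1+\eps\lambda .
\end{gathered}
\end{equation}
The function $a$ is holomorphic and vanishes at infinity. We have
$\exp(2\pi i\,z\cdot C)=u^2/a$, and exchanging the two solutions $u$ reflects
$z$ in a root $(0,C,k)$. So \eqref{blow} defines a holomorphic map to
$\fM(N')$.

For $\eps=0$ take the solution $u$ near $1$. Then $g$ is recovered from $z$
through $u=(1+\exp(-2\pi i\,z\cdot C))^{-1}$. Use \eqref{blow} to glue
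$\{|\lambda|<2R\}\times\fM(N')$ to $\{R<|\lambda|\le\infty\}\times N'_\C$. For
$\eps=0$, the curve $f$ is a section with normal bundle $f^*T$. By \ref{def}
it deforms to a section $s_\eps$, which gives $f_\eps$.

Take the larger solution $u$. Then $|a|^{1/2}\le|u|\le|\lambda|$. So, up to a
bounded term, $-2\pi\Im z$ is $\log|\lambda|$ times a point of our segment.
Hence for $|\lambda|>R$ only the roots $\pm(0,C,k)$ are met. This happens
where $(1+\eps\lambda)^2=4a$. By Rouch\'e's theorem this equation has two
solutions, both simple and near $-1/\eps$.

At infinity $u\sim\eps\lambda$, so the degree is $H'-C$. The Hodge degree is
unchanged. The derivative of \eqref{blow} is a map $s_\eps^*T\to f_\eps^*T$
with torsion cokernel, so $H^1(f_\eps^*T)=0$. \qed

\pph \label{step} {\bf Proposition.}
{\it If there is a good curve for $F_i$, $i<m$, then there is one for
$F_{i+1}$.}

\pf The classes $H_i$ and $H_{i+1}$ are ample and $C=C_{i+1}$ is a simple
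root, so \ref{glue} applies with $N'=N$. The old vanishing cycles are
unchanged.

Near $-1/\eps$, the function $(1+\eps\lambda)/\sqrt a=2\cos(\pi z\cdot C)$ is
a coordinate, as in (V3). Join the base point to the two new critical values,
and to infinity, by paths on which $|u|^2>|a|$. Choose them so that the new
cycles come last. These paths lift to $\cG$, and the new cycles are
$V_{C,k},V_{C,k+1}$ for some $k$.

By \ref{dict} they are shifts of $\OO_C(k-1)$ and $\OO_C(k)$. These are the
restrictions to $S$ of the corresponding line bundles on the exceptional
divisor, pulled back from $C$. By Orlov's blowup formula \cite{Or}, those two
sheaves complete the pullback of a full exceptional collection on $F_i$ to one
on $F_{i+1}$. \qed

\pph \label{caseIII} {\bf Proposition.}
{\it In case {\rm(III)} there is a good curve for $F_0$.}

\pf Let $C$ be the class of the exceptional divisor of $F_0\to\P^3$. On $S$ we
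have $C=C'+\sum\delta_j$. Here $C'$ is a smooth rational section and the
$\delta_j$ are the vertical curves, so $C'\cdot\delta_j=1$ and
$C\cdot\delta_j=-1$.

The lattice $N'=\Z h\oplus\Z C$ is that of case (I) for the family 2-33. So
the modular curve of $\P^3$ is admissible for $N'$, and \ref{glue} gives a
curve $f_\eps$ of degree $H_0=4h-C$.

\smallskip
\emph{No new nodes in $\fM(N)$.} The class $4h-tC$ is ample for $0<t\le1$. The
reflections in the $\delta_j$ take $4h+tC$ to $4h+tC'$, which for $t>0$ is
positive on every $(-2)$-curve other than $C'$. So only the roots
$(0,\delta,k)$ with $\delta$ vertical could be met.

The function $p=\exp(2\pi i\,\sigma\cdot\delta)$ is a unit on
$R<|\lambda|\le\infty$, and $\exp(2\pi i\,z\cdot\delta)=pu$. On this disc the
roots in question are met at the zeros of
$$\Theta=(1-pu)(1-pa/u)=1-p(1+\eps\lambda)+p^2a,$$
which has a simple pole at infinity.

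On the inner disc, $(0,\delta,0)$ is invariant under monodromy. Let $l\ge0$ be
the number of zeros of its period there. The Hodge degree is $1$, so $\Theta$
has winding number $l+1$ on the boundary circle. It therefore has
$1-(l+1)=-l$ zeros outside. Both counts vanish, and $f_\eps$ is admissible for
$N$.

\smallskip
\emph{Vanishing cycles.} Go from the inner disc to infinity along the ray
$\eps\lambda>0$, and to the two new critical values along the ray
$\eps\lambda<0$. Choose the paths so that the new cycles come last. On them,
$\Re(z\cdot\delta_j)$ is small. So they differ from paths in $\cG$ only by
half-turns about the hyperplanes of the roots $(0,\delta_j,0)$.

By \ref{dict}, these half-turns act by the commuting twists $T_j$ in
$\OO_{\delta_j}(-1)$, and these twists fix every $\OO(kh)$. Up to shifts, the
vanishing cycles are therefore the images of
\begin{equation}\label{coll}
\OO,\ \OO(h),\ \OO(2h),\ \OO(3h),\ \OO_{C'}(k),\ \OO_{C'}(k+1)
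\end{equation}
under some product of powers of the $T_j$.

The restriction of Orlov's collection on $F_0$ is the image of \eqref{coll}
under $\prod T_j^{-1}$. This follows from the exact sequences
$$0\to\bigoplus\OO_{\delta_j}(-1)\to\OO_C(k)\to\OO_{C'}(k)\to0 ,$$
where $\OO_C(k)$ is pulled back from the line. So the vanishing cycles are the
image of the restricted collection under some $\Phi=\prod T_j^{n_j}$.

The product of the six twists in the restricted collection is
$\otimes\OO(-H_0)[2]$ (see \cite[\S2]{NV}). The product of the six Dehn twists
is $\mu_{-H_0}$ up to a shift. Applying both to $\OO$, we find that
$\Phi\,\OO(-H_0)$ is a shift of $\OO(-H_0)$. The shift is zero, because $\Phi$
changes nothing away from the $\delta_j$. On the other hand, $\Phi$ shifts the
graded space $\Hom^*(\OO_{\delta_j}(-1),\OO(-H_0))$ by $n_j$. This space is
nonzero, since $H_0\cdot\delta_j=1$. So all $n_j=0$. \qed

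\pph {\bf Proof of Theorem \ref{main}.}
By \ref{caseI}, \ref{caseII} and \ref{caseIII} there is a good curve for
$F_0$. By \ref{step} there is then one for $F_\omega$. It has
$\operatorname{rk}K_0(F_\omega)=2\rho+2$ nodes, so it defines a model of type
$(F,\omega)$. Its construction used only the lattice $N$. For minimal $F$ it
is the curve of \ref{table}, whose monodromy is that of the regularized
quantum $D$-module \cite{Go1}. \qed

\pph {\bf Remarks and credits.}
Three questions are not settled here. For $\rho>1$ our pencils have the
expected lattice, monodromy at infinity and Hodge degree. However, we have not
identified their periods with the quantum periods of $F$, nor the pencils with
those of \cite{DHKOP}. We treat general integral polarizations only, and we do
not claim that every member of a family occurs as $F_\omega$. Finally, the
mirrors of Fano threefolds with $h^{1,2}>0$ are not Lefschetz fibrations, and
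the method does not apply to them.

Equivalences of this kind were proved for del Pezzo surfaces by Auroux,
Katzarkov and Orlov \cite{AKO}. For toric varieties, with noncompact fibres,
they were proved by Abouzaid \cite{Ab}. We rely on Hacking and Keating
\cite{HK} for the smoothness and the Picard lattice of the mirror K3 surface.

The modular curves of the first four rows are Golyshev's \cite{Go1,Go2}. The
corresponding groups of spherical twists were determined by Nordskova and Van
den Bergh \cite{NV}, and the summand argument in \ref{slag} also appears
there. The region $\cG$ is modelled on Bridgeland's geometric chamber
\cite{Br}. The use of phases to bound Floer degrees goes back to Thomas and
Yau \cite{TY}; see \cite{St} for recent work on spheres in K3 surfaces.

The resolution in \ref{helix} follows Bondal and Polishchuk \cite{BP}, and the
generation argument in \ref{equiv} follows Seidel \cite{Se2}. Antisymplectic
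involutions were related to duality in \cite{CMS,So}, and Bai and Haney
\cite{BH} use them to prove that Floer coordinate rings are commutative.

\end{document}
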